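\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
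\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\xX}{\mathscr X}
\newcommand{\vep}{\varepsilon}
\newcommand{\dm}{\mathsf d}

\title[A prime orbit theorem for singular flows]{A Prime Orbit Theorem for Multi-Singular Hyperbolic Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact asymptotics of the number of periodic orbits in a multi-singular hyperbolic set of a $C^1$ flow, when the set is isolated or is a chain recurrence class and has entropy $h>0$. There are finitely many ergodic measures of maximal entropy. Each mixing one accounts for $e^{ht}/(ht)$ orbits of period at most $t$, and each of the others for $e^{ht}/t$ times an explicit periodic function. This replaces the two-sided bounds of Pacifico, Yang, Yang and Zheng by an asymptotic formula, and removes their hypothesis that all periodic orbits are homoclinically related. For the Lorenz attractor we obtain the asymptotic $e^{ht}/(ht)$. The formula also holds for a $C^1$ open and dense set of star flows with positive entropy, and for all such flows in dimension at most four.
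\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a weakly mixing basic set of an Axiom~A flow with entropy $h>0$, the number of periodic orbits of period at most $t$ is asymptotic to $e^{ht}/(ht)$. This prime orbit theorem is due to Margulis \cite{Mar} for Anosov flows and to Parry and Pollicott \cite{PP} in general. It sharpens the bounds of order $e^{ht}/t$ found by Bowen \cite{Bow}. If the basic set is not weakly mixing, the factor $1/h$ is replaced by a periodic function of $t$.

This theory does not cover flows, such as the Lorenz flow, in which recurrent regular orbits accumulate on an equilibrium. In dimension three the robust examples are described by the singular hyperbolicity of Morales, Pacifico and Pujals \cite{MPP}. In arbitrary dimension the appropriate notion is the multi-singular hyperbolicity of Bonatti and da Luz \cite{BdL}, which holds for an open and dense set of star flows.

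Several estimates for the number of periodic orbits of singular flows are known. Wu, Yang and Zhang \cite{WYZ} showed that $C^1$ generically the exponential growth rate is at least $h$. Morales, Rego and Wen \cite{MRW} showed that it is finite for an open and dense set of star flows; see also \cite{Mor}. For $C^{1+\beta}$ flows with a regular hyperbolic measure of maximal entropy, a lower bound $Ce^{ht}/t$ follows from the codings of Li and Liu \cite{LL} and of Buzzi, Crovisier, Lima, Luo and Yang \cite{BCLLY}. The closest result to ours is due to Pacifico, F.~Yang, J.~Yang and Zheng \cite{PYYZ}, who build on the thermodynamic formalism of \cite{PYY}. They consider a multi-singular hyperbolic chain recurrence class with positive entropy whose periodic orbits are all homoclinically related. They prove that the number of orbits lies between $C^{-1}e^{ht}/t$ and $Ce^{ht}/t$, both cumulatively and in a sufficiently long window of periods, and that these orbits equidistribute. They leave the prime orbit asymptotic open. In discrete time, an exact asymptotic was recently obtained by G.~Liao and Tong \cite{LT} for smooth surface diffeomorphisms.

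The first aim of this paper is to prove the prime orbit theorem for multi-singular hyperbolic sets. We work in the $C^1$ category, allow windows of any length, and assume neither transitivity nor any homoclinic relation. The second aim is to extend the formula to star flows, including non-generic ones.

As in the work of Margulis, and in its non-uniform versions such as \cite{CKW}, the count is derived from mixing and from an exact scaling property of the measure of maximal entropy. The difficulty here is that there is no local product structure from which to read off the scaling. We obtain it by counting. A piece of orbit is inserted or removed at a small positive density of places along typical orbits; if the measure did not scale correctly, this would create more periodic orbits than the entropy allows. The resulting inequality, Proposition~\ref{p.surgery}, is an analogue of the Lanford--Ruelle theorem \cite{LR}, and its proof adapts Kesten's pattern exchange argument for self-avoiding walks \cite{Kes}. The same inequality gives mixing up to a period, through the Hopf argument in the form of Babillot \cite{Bab} and Coud\`ene \cite{Cou}. The proofs do not use Komuro expansivity or any other result of \cite{PYYZ,PYY}.

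\subsection{Background}

Let $X$ be a $C^1$ vector field on a closed Riemannian manifold $M$ of dimension $\dm$, with flow $(f_t)$. Write $\Sing(X)$ for its set of zeros and $\Reg(X)$ for the complement. For $x\in\Reg(X)$ let $N(x)=X(x)^\perp$. The \emph{linear Poincar\'e flow} $\psi_t:N(x)\to N(f_tx)$ is $Df_t$ followed by orthogonal projection, and its scaled version is
\[
\psi_t^*|_{N(x)}=\frac{|X(x)|}{|X(f_tx)|}\,\psi_t|_{N(x)}.
\]
A $\psi_t$-invariant splitting $N=E\oplus F$ is \emph{$(\eta,T)$-dominated} if
\[
\|\psi_t|_{E(x)}\|\,\|\psi_{-t}|_{F(f_tx)}\|\le e^{-\eta t}\qquad\text{for all $x$ and all } t\ge T.
\]
The condition is the same for $\psi^*_t$. A compact invariant set $\Gamma$ is a \emph{dominated set of index $j$} if $\Gamma\cap\Reg(X)$ carries such a splitting with $\dim E=j$. The splitting is then unique and continuous, and its angle is bounded below in terms of $X,\eta,T$.

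A hyperbolic singularity is \emph{Lorenz-like} if its stable space has a dominated splitting $E^{ss}\oplus E^c$ with $\dim E^c=1$, and the sum of the exponent along $E^c$ and the smallest positive exponent is positive. The following formulation is that of \cite{CLYZ}, as used in \cite{PYYZ}.

\begin{definition}\label{d.msh}
A dominated set $\Lambda$, with splitting $E\oplus F$, is \emph{multi-singular hyperbolic} if:
\begin{enumerate}
\item for every small compact isolating neighborhood $V$ of $\Lambda\cap\Sing(X)$ there are $\eta,T>0$ such that $\|\psi_t|_{E(x)}\|$ and $\|\psi_{-t}|_{F(f_tx)}\|$ are at most $e^{-\eta t}$ when $t\ge T$ and $x,f_tx\in\Lambda\setminus V$;
\item every singularity $\sigma\in\Lambda$ is Lorenz-like for $X$ with $\dim E^{ss}=\dim E$, or for $-X$ with $\dim E^{ss}=\dim F$, and the corresponding strong manifold meets $\Lambda$ only at $\sigma$.
\end{enumerate}
\end{definition}

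A compact invariant set is \emph{isolated} if it is the maximal invariant set of one of its neighborhoods. Two hyperbolic periodic orbits are \emph{homoclinically related in $\Lambda$} if $\Lambda$ contains transverse heteroclinic orbits joining them in both directions. For a chain recurrence class this is the usual homoclinic relation.

Invariant measures are always probability measures, and their neighborhoods are taken in the weak-* topology. An invariant measure is \emph{regular} if it gives zero mass to $\Sing(X)$. For such a measure $\psi_t$ and $\psi_t^*$ have the same Lyapunov exponents. A regular ergodic measure is \emph{hyperbolic} if none of these vanishes, and its \emph{index} is the number of negative ones. We write MME for a measure of maximal entropy of the invariant set under consideration.

\subsection{Statement of main results}

We keep the notation of \cite{PYYZ}. Thus $\cP(\Lambda)$ is the set of non-singular periodic orbits in $\Lambda$, $\ell(\gamma)$ is the prime period of $\gamma$, and $\mu_\gamma$ is the invariant measure on $\gamma$. For $\Delta\in(0,\infty]$ put
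\[
\Pi_\Lambda(t,\Delta)=\{\gamma\in\cP(\Lambda):t-\Delta<\ell(\gamma)\le t\},\qquad \Pi_\Lambda(t)=\Pi_\Lambda(t,\infty).
\]
Given $h>0$, define
\[
\Theta_0(t,\Delta)=\frac{1-e^{-h\Delta}}h,\qquad
\Theta_c(t,\Delta)=c\sum_{\substack{n\in\ZZ\\ t-\Delta<nc\le t}}e^{h(nc-t)}\quad(c>0).
\]
For $c>0$ the function $\Theta_c(\cdot,\infty)$ is $c$-periodic, bounded away from zero, and has mean $1/h$.

\begin{main}\label{m.A}
Let $\Lambda$ be a multi-singular hyperbolic set of a $C^1$ vector field. Assume that $\Lambda$ is isolated or is a chain recurrence class, and that $h=h_{\rm top}(X|_\Lambda)>0$. Then the ergodic MMEs form a non-empty finite set $\{\mu_1,\dots,\mu_k\}$. There are numbers $c_i\ge0$, with $c_i=0$ exactly when $\mu_i$ is mixing, such that for every $\Delta\in(0,\infty]$, as $t\to\infty$,
\begin{equation}\label{e.A1}
\#\Pi_\Lambda(t,\Delta)=\frac{e^{ht}}t\Big(\sum_{i=1}^k\Theta_{c_i}(t,\Delta)+o(1)\Big).
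\end{equation}
More generally, for every continuous function $\varphi$,
\begin{equation}\label{e.A2}
\sum_{\gamma\in\Pi_\Lambda(t,\Delta)}\int\varphi\,d\mu_\gamma
=\frac{e^{ht}}t\Big(\sum_{i=1}^k\Theta_{c_i}(t,\Delta)\int\varphi\,d\mu_i+o(1)\Big).
\end{equation}
\end{main}

Multi-singular hyperbolicity is an open property \cite{CLYZ}. Hence, when $\Lambda$ is isolated, Theorem~\ref{m.A} also applies to its continuation for every nearby vector field with positive entropy there, and no genericity is needed. Under the hypotheses of the counting theorem of \cite{PYYZ}, the formula becomes the classical dichotomy.

\begin{main}\label{m.B}
In Theorem~\ref{m.A}, assume also that any two periodic orbits of $\Lambda$ are homoclinically related in $\Lambda$. Then there is a unique MME $\mu$, and one of the following holds.
\begin{enumerate}
\item The periods generate a dense subgroup of $\RR$, the measure $\mu$ is mixing, and
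\[
\#\Pi_\Lambda(t)\sim\frac{e^{ht}}{ht},\qquad
\#\Pi_\Lambda(t,\Delta)\sim(1-e^{-h\Delta})\frac{e^{ht}}{ht}\quad\text{for every }\Delta>0.
\]
\item The periods generate $c\ZZ$ for some $c>0$, the measure $\mu$ is not mixing, and
\[
\#\{\gamma\in\cP(\Lambda):\ell(\gamma)=nc\}\sim e^{hnc}/n .
\]
\end{enumerate}
The average of $\mu_\gamma$ over $\Pi_\Lambda(t,\Delta)$ converges to $\mu$, for all $\Delta\in(0,\infty]$ in case (1) and all $\Delta\in[c,\infty]$ in case (2). Case (1) holds as soon as $\Lambda$ carries some regular mixing measure.
\end{main}

Case (2) occurs for a horseshoe suspended with a constant roof. For the Lorenz attractor it is ruled out by the theorem of Luzzatto, Melbourne and Paccaut \cite{LMP} that the SRB measure is mixing. They treat geometric Lorenz attractors whose one-dimensional map is locally eventually onto. By Tucker's work \cite{Tuc}, this class contains the attractor of the Lorenz equations with the classical parameters.

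\begin{corollary}\label{c.Lorenz}
Let $\Lambda$ be a geometric Lorenz attractor as in \cite{LMP}, for instance the classical Lorenz attractor. Then $\#\Pi_\Lambda(t)\sim e^{ht}/(ht)$.
\end{corollary}

\subsection{Application to star flows}

A \emph{star} vector field is one with a $C^1$ neighborhood in which all singularities and periodic orbits are hyperbolic. Such vector fields form an open set $\xX^1_*(M)$.

\begin{main}\label{m.C}
Let $X\in\xX^1_*(M)$ have entropy $h>0$.
\begin{enumerate}
\item $X$ has an MME, $\frac1t\log\#\Pi_M(t)\to h$, and $\liminf_{t\to\infty}te^{-ht}\#\Pi_M(t)>0$.
\item Suppose that no chain recurrence class carries two ergodic MMEs of $X$ whose indices differ by two or more. Then the conclusions of Theorem~\ref{m.A} hold for $\Lambda=M$. This applies to every $X$ if $\dim M\le4$, and to every $X$ in an open and dense subset of $\xX^1_*(M)$ in any dimension.
\item For $X$ in a residual subset of $\xX^1_*(M)$, all ergodic MMEs are mixing and $\#\Pi_M(t)\sim ke^{ht}/(ht)$, where $k$ is their number.
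\end{enumerate}
\end{main}

By the uniqueness theorem that \cite{PYYZ} quotes from \cite{PYY}, one has $k=1$ on an open and dense set. We do not know whether the index condition in (2) can fail, and we obtain no error term in \eqref{e.A1}.

\section{Preliminaries}

\subsection{The scaled metric}

Let $d^*$ be the distance on $\Reg(X)$ defined by the norms $|v|/|X(x)|$, $v\in T_xM$. This expresses Liao's scaling as a change of metric, as is done in \cite{BCLLY}. We have $d\le\|X\|_{C^0}d^*$ and $d^*(x,f_tx)\le|t|$, and $\log|X|$ is Lipschitz for $d^*$. There is $c_X>0$ such that $f_t$ is $e^{c_X|t|}$-Lipschitz for $d^*$ and $\|\psi_t^*\|\le e^{c_X|t|}$. The Bowen metrics of $d$ and $d^*$ over $[0,t]$ are denoted by $d_t$ and $d^*_t$.

For $x\in\Reg(X)$ put $e_x(v)=\exp_x(|X(x)|v)$ and $N_\rho(x)=\{v\in N(x):|v|\le\rho\}$. We use Liao's uniform estimates in the following form; see \cite[Section 2]{GY} and \cite[Section 2]{WW}.

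\begin{lemma}\label{l.Liao}
There are $\rho_0\in(0,1)$ and $C>1$ such that, for all $x\in\Reg(X)$, the map $(v,s)\mapsto f_s(e_x(v))$ is an embedding of $N_{\rho_0}(x)\times[-\rho_0,\rho_0]$ which is $C$-bi-Lipschitz for $d^*$ and whose image contains the $d^*$-ball of radius $\rho_0/C$ about $x$.

For each $T>0$ there are $\rho_T,C_T>0$ and a function $\omega_T$, tending to $0$ at $0$, with the following property. For $x\in\Reg(X)$ and $0\le t\le T$ there are $C^1$ maps $\tau$ and $P_{t,x}$ on $N_{\rho_T}(x)$ such that $P_{t,x}(0)=0$ and
\begin{gather*}
f_{\tau(v)}(e_x(v))=e_{f_tx}(P_{t,x}(v)),\qquad|\tau(v)-t|\le C_T|v|,\\
\|D_vP_{t,x}-\psi_t^*|_{N(x)}\|\le\omega_T(|v|).
\end{gather*}
\end{lemma}

Put $\Sigma(z)=e_z(N_{\rho_0}(z))$. Two visits of an orbit to $\Sigma(z)$ are more than $\rho_0$ apart in time. An invariant measure $\nu$ induces a finite measure on $\Sigma(z)$,
\[
\hat\nu(Z)=u^{-1}\nu(f_{[0,u]}Z),\qquad 0<u\le\rho_0,
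\]
which does not depend on $u$. For compact $Z$, the map $\nu\mapsto\hat\nu(Z)$ is upper semicontinuous. An invariant set of full $\nu$-measure has full $\hat\nu$-measure. If $\nu$ is ergodic, almost every orbit visits $Z$ with frequency $\hat\nu(Z)$. In particular $\#(\gamma\cap Z)=\ell(\gamma)\hat\mu_\gamma(Z)$.

An \emph{arc} $(x,I)$ is the piece of regular orbit $s\mapsto f_sx$, $s\in I$, where $I$ is a compact interval or a closed half-line. We abbreviate $(x,[0,t])$ to $(x,t)$, and write $x^-=(x,(-\infty,0])$ and $x^+=(x,[0,\infty))$. The \emph{empirical measure} of $(x,t)$ is $\frac1t\int_0^t\delta_{f_sx}\,ds$. Finite arcs are compared in the metric
\[
D^*\big((x,t),(y,t')\big)=\max\Big\{|t-t'|,\ \sup_{s\ge0}d^*(f_{\min(s,t)}x,f_{\min(s,t')}y)\Big\}.
\]

On the regular part of a dominated set define the bounded continuous functions
\[
a^E_T(x)=\tfrac1T\log\|\psi^*_T|_{E(x)}\|,\qquad a^F_T(x)=\tfrac1T\log\|\psi^*_{-T}|_{F(x)}\|.
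\]
Statements about a zero bundle are to be ignored. For any regular invariant measure, these functions converge almost everywhere as $T\to\infty$. We call the limits $\lambda^E$ and $\lambda^F$. For all $t\ge0$,
\begin{equation}\label{e.average}
\|\psi_t^*|_{E(x)}\|\le\exp\Big(c_XT+\int_0^ta^E_T(f_sx)\,ds\Big),
\end{equation}
and symmetrically for $F$ in negative time. Indeed, for a unit vector $v\in E(x)$, the function $\phi(s)=\log|\psi_s^*v|$ is $c_X$-Lipschitz and satisfies $\phi(s+T)-\phi(s)\le Ta^E_T(f_sx)$. Integrating over $s\in[0,t]$ gives \eqref{e.average}.

\subsection{Standing assumptions}

From now on $\Lambda$ is a compact invariant set with entropy $h>0$ and the following properties.
\begin{itemize}
\item[(H1)] $\Lambda$ is isolated or is a chain recurrence class.
\item[(H2)] The singularities and periodic orbits in $\Lambda$ are hyperbolic. There are $\eta_0,T_0>0$ such that the hyperbolic splitting $E\oplus F$ of every $\gamma\in\cP(\Lambda)$ is $(\eta_0,T_0)$-dominated, with $\int a^E_{T_0}d\mu_\gamma\le-\eta_0$ and $\int a^F_{T_0}d\mu_\gamma\le-\eta_0$.
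\item[(H3)] Every ergodic measure on $\Lambda$ with positive entropy is hyperbolic, and its support is a dominated set of the same index.
\end{itemize}
Hyperbolic singularities and periodic orbits are isolated invariant sets, so each $\Pi_\Lambda(t)$ is finite. By Ruelle's inequality for $f_{\pm1}$, the index in (H3) lies between $1$ and $\dm-2$.

\begin{lemma}\label{l.H}
Properties (H1)--(H3) hold under the assumptions of Theorem~\ref{m.A}. They also hold for $\Lambda=M$ when $X$ is a star vector field. Every regular ergodic measure on a multi-singular hyperbolic set is hyperbolic of index $\dim E$.
\end{lemma}

\begin{proof}
The last assertion follows from Definition~\ref{d.msh}(1) and Poincar\'e recurrence to the complement of $V$. It gives (H3) in the first case. For star vector fields, (H3) is proved in \cite[Theorem 5.6]{SGW} and \cite[Lemma 2.6]{LSWW}; see also \cite[Theorem 3.3]{WYZ}. Property (H1) is clear.

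For (H2) we use the following theorem of Liao \cite{Liao}; see also \cite{SGW,BdL}. Suppose that, for some open set $U\supset\Lambda$, all singularities and periodic orbits in $U$ of all vector fields near $X$ are hyperbolic. Then there are $\eta,T>0$ such that each $\gamma\in\cP(\Lambda)$ with $\ell(\gamma)\ge T$ is $(\eta,T)$-dominated and satisfies
\[
\prod_{0\le i<\lfloor\ell(\gamma)/T\rfloor}\|\psi_T|_{E(f_{iT}x)}\|\le e^{-\eta\ell(\gamma)}\qquad\text{for all }x\in\gamma,
\]
and likewise for $\psi_{-T}$ on $F$. (The theorem is often stated for $U=M$; its proof only perturbs near one periodic orbit.) The hypothesis holds for star vector fields by definition. It holds for a multi-singular hyperbolic set because the maximal invariant set in a small neighborhood is multi-singular hyperbolic for all nearby vector fields \cite[Theorem B]{CLYZ}.

Take logarithms and integrate over $\gamma$. The scaling factor integrates to zero, and we get the inequalities in (H2). The finitely many orbits of period less than $T$ are included by decreasing $\eta$ and replacing $T$ by a multiple.
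\end{proof}

Let $\Lambda_j$ be the closure of the union of the orbits in $\cP(\Lambda)$ of index $j$. Uniform domination passes to limits, so $\Lambda_j$ is a dominated set of index $j$. If orbits $\gamma_n$ of index $j$ satisfy $\mu_{\gamma_n}\to\nu$ with $\nu$ regular, then the inequalities of (H2) pass to $\nu$. By subadditivity,
\begin{equation}\label{e.limit}
\nu(\Lambda_j)=1,\qquad\int\lambda^Ed\nu\le-\eta_0,\qquad\int\lambda^Fd\nu\le-\eta_0.
\end{equation}
In particular, if $\nu$ is ergodic then it has index $j$.

\subsection{Separation of periodic orbits}

The following lemma is the only form of expansivity that we need.

\begin{lemma}\label{l.sep}
There are $\rho_1\in(0,\rho_0)$ and $T_1>0$ with the following property. Let $(p_i,s_i)$ and $(q_i,s_i')$, $i\in\ZZ/m\ZZ$, be arcs with $f_{s_i}p_i=p_{i+1}$ and $f_{s_i'}q_i=q_{i+1}$. Assume that $p_0\in\Lambda$, and that $s_i\ge T_1$ and $D^*((p_i,s_i),(q_i,s'_i))\le\rho_1$ for all $i$. Then $q_0=f_up_0$ for some $|u|\le\rho_0$.
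\end{lemma}

\begin{proof}
Take $T_1\ge T_0$ with $\eta_0T_1>c_XT_0+\log4$. Cut the arcs $(p_i,s_i)$ into steps with lengths in $[T_1,2T_1]$, and let $(x_n)$ be the cyclic sequence of cut points, with $x_0=p_0$. Let $H_n$ be the scaled linear Poincar\'e map of the $n$th step. Put $A_n=\log\|H_n|_E\|$ and $B_n=-\log\|(H_n|_F)^{-1}\|$. By (H2) and \eqref{e.average},
\[
e^{B_n}\ge4e^{A_n},\qquad\prod_n2e^{A_n}<1,\qquad\prod_n\tfrac12e^{B_n}>1.
\]
Use the norm $\|v\|=\max(|v^E|,|v^F|)$. By Lemma~\ref{l.Liao}, the second orbit crosses the sections $\Sigma(x_n)$ at points $e_{x_n}(v_n)$, where $(v_n)$ is a cyclic orbit of the maps $P_{t,x}$ and $\|v_n\|=O(\rho_1)$. If $\rho_1$ is small, then
\[
\|v_{n+1}-H_nv_n\|\le\tfrac12e^{-2c_XT_1}\|v_n\|.
\]
Suppose that $|v_n^F|\ge|v_n^E|$ for some $n$. Then $|v^F_{n+1}|\ge\frac12e^{B_n}|v^F_n|\ge|v^E_{n+1}|$, and going once around the cycle gives $v_n=0$. If there is no such $n$, then $0<|v^E_{n+1}|\le2e^{A_n}|v_n^E|$ for all $n$, which is impossible. Hence all $v_n$ vanish.
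\end{proof}

\section{Hyperbolic blocks and shadowing}\label{s.blocks}

In this section $\Gamma\subset\Lambda$ is a dominated set whose bundles $E$ and $F$ are both non-zero.

\subsection{Gauges and blocks}

We measure hyperbolicity with Lipschitz functions, because their integrals are stable under exponential shadowing even for a $C^1$ flow.

\begin{definition}\label{d.gauge}
A \emph{gauge} on $\Gamma$ is a pair of Lipschitz functions $\alpha^E,\alpha^F:M\to\RR$, positive on $\Gamma\cap\Sing(X)$, for which there are $C_0\ge1$ and $\chi>0$ such that
\begin{align*}
\|\psi_t^*|_{E(x)}\|&\le C_0\exp\Big(-\chi t+\int_0^t\alpha^E(f_sx)\,ds\Big),\\
\|\psi_{-t}^*|_{F(x)}\|&\le C_0\exp\Big(-\chi t+\int_{-t}^0\alpha^F(f_sx)\,ds\Big)
\end{align*}
for all regular $x\in\Gamma$ and $t\ge0$. The gauge is \emph{adapted} to a measure if both functions have negative integral. The \emph{block} of level $L\ge0$ is
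\begin{equation}\label{e.block}
K_L=\Big\{x\in\Gamma:\int_0^t\alpha^E(f_sx)\,ds\le L,\ \int_{-t}^0\alpha^F(f_sx)\,ds\le L\ \ \forall t\ge0\Big\}.
\end{equation}
\end{definition}

Blocks are compact and contain no singularity. They play the role of the sets of hyperbolic times away from the singularities in \cite{PYY}. If $\|\alpha\|$ is the larger of the two sup norms, then
\begin{equation}\label{e.shift}
f_s(K_L)\subset K_{L+\|\alpha\||s|}.
\end{equation}
If the gauge is adapted to an ergodic measure $\mu$ on $\Gamma$, then $\mu(K_L)\to1$ as $L\to\infty$.

\begin{lemma}\label{l.gauge}
Given finitely many regular invariant measures on $\Gamma$ and numbers $\chi,m,\zeta>0$, there is a function $\alpha^E\ge-m$ as in Definition~\ref{d.gauge} such that each of these measures $\nu$ satisfies
\[
\int\alpha^Ed\nu\le\int\max(\lambda^E+\chi,-m)\,d\nu+\zeta.
\]
The same holds for $F$. In particular, finitely many hyperbolic ergodic measures on $\Gamma$ of index $\dim E$ have a common adapted gauge.
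\end{lemma}

\begin{proof}
For large $T$, the function $\phi=\max(a_T^E+\chi,-m)$ satisfies the integral bounds with $\zeta/2$. Extend it by $\sup|\phi|+1$ on $\Gamma\cap\Sing(X)$ and by $-m$ outside $\Gamma$. The extension is bounded and upper semicontinuous, hence a decreasing limit of Lipschitz functions. By \eqref{e.average} and monotone convergence, any sufficiently late term will do.
\end{proof}

We shall use the Pliss lemma in the following form. If $\nu$ is invariant and $\alpha\ge-m$ is continuous, with $m>0$, then
\begin{equation}\label{e.Pliss}
\nu\Big\{x:\int_0^t\alpha(f_sx)\,ds\le0\ \ \forall t\ge0\Big\}\ge-\frac1m\int\alpha\,d\nu,
\end{equation}
and likewise in negative time. This holds because, by the maximal ergodic theorem, $\alpha$ has non-negative integral over the complementary set.

For regular $z\in\Gamma$, give $N(z)$ the norm $\|v\|=\max(|v^E|,|v^F|)$. For small $r$ put
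\[
\Sigma_r(z)=e_z(\{\|v\|\le r\})\subset\Sigma(z).
\]
By \eqref{e.shift}, if $z\in\supp(\mu|_{K_L})$ then $\hat\mu(K_{L+1}\cap\Sigma_r(z))>0$ for all $r>0$.

\begin{lemma}\label{l.lsc}
Let the gauge be adapted to an ergodic measure $\mu$ on $\Gamma$, and let $\nu_n\to\mu$ be invariant measures on $\Gamma$. If $L<L'$ and $r<r'$, then
\[
\liminf_{n\to\infty}\hat\nu_n(K_{L'}\cap\Sigma_{r'}(z))\ge\hat\mu(K_L\cap\Sigma_r(z)).
\]
\end{lemma}

\begin{proof}
Write $\int\alpha^Ed\mu=-2m$ and fix $\zeta>0$. By the ergodic theorem, for large $T$ the continuous function
\[
\bar\alpha=\max\Big(m+\frac1T\int_0^T\alpha^E\circ f_s\,ds,\,-m\Big)
\]
has $\mu$-integral less than $-(1-\zeta)m$. The same then holds for $\nu_n$ with $n$ large. By \eqref{e.Pliss}, outside a set of $\nu_n$-measure $\zeta$ we have $\int_0^t\alpha^E(f_sx)\,ds\le\|\alpha\|T-mt$ for all $t\ge0$. Treat $\alpha^F$ in the same way. We obtain $t_0$ such that, for large $n$ and outside a set of $\nu_n$-measure $2\zeta$, both integrals in \eqref{e.block} are non-positive for all $t\ge t_0$.

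Let $L''=(L+L')/2$, and take $u\in(0,\rho_0]$ with $\|\alpha\|u<L''-L$. Let $O$ be the open set of those points of $f_{(0,u)}(\operatorname{int}\Sigma_{r'}(z))$ at which both integrals are less than $L''$ for all $t\le t_0$. By \eqref{e.shift}, $O$ contains $f_{(0,u)}(K_L\cap\Sigma_r(z))$. Up to a set of $\nu_n$-measure $2\zeta$, it is contained in $f_{(0,u)}(K_{L'}\cap\Sigma_{r'}(z))$. Since $\liminf\nu_n(O)\ge\mu(O)$ and $u$ is independent of $\zeta$, the lemma follows.
\end{proof}

\subsection{Shadowing}

Fix a block $K=K_L$. A \emph{closed chain} is a cyclically ordered finite list of finite arcs. An \emph{open chain} is a finite list that starts with an arc $x^-$, ends with an arc $y^+$, and has finite arcs in between. Either is an \emph{$r$-chain in $K$} if each junction between consecutive arcs is given a center $z_i\in K$ such that the two endpoints meeting there lie in $K\cap\Sigma_r(z_i)$.

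The next result is a version of Liao's shadowing lemma; see \cite{Gan,HW}. The use of weights in the proof comes from Liao and Gan. We give the proof because we need the factor $1+\vep$ and the control of time.

\begin{proposition}\label{p.shadow}
For each block $K$ and $\vep\in(0,1]$ there are $r_0,T_*,C_*,\lambda>0$ such that every $r$-chain in $K$, with $r\le r_0$ and all arcs of length at least $T_*$, is \emph{traced} by an orbit in the following sense. There is a point $y_i\in\Sigma_{(1+\vep)r}(z_i)$ for each junction. For each arc $(x,I)$ of the chain there is an arc $(y,I')$, its \emph{trace}, whose endpoints are the corresponding points $y_i$. The endpoints of $I'$ are within $C_*r$ of those of $I$, and
\begin{equation}\label{e.trace}
d^*(f_sx,f_sy)\le C_*r\,e^{-\lambda\dist(s,\partial I)}\qquad\text{for all }s\in I.
\end{equation}
A closed chain is traced by an orbit in $\cP(\Lambda)$ of index $\dim E$.
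\end{proposition}

\begin{proof}
Put $\kappa=\log(20/\vep)$ and $\lambda=\chi/2$. Take $T$ so large that the splitting is $(\eta,T)$-dominated with $\eta T\ge2\kappa$, and that $\log C_0+\kappa\le\lambda T$. Let $T_*\ge\max(2T,L/\lambda)$.

\smallskip\noindent\emph{Weights.}
Cut each arc $(x,I)$ at times $t_n$ into steps with lengths in $[T,2T]$, by a rule depending only on the arc. Define $A_n$ and $B_n$ as in the proof of Lemma~\ref{l.sep}. Domination gives $A_n+\kappa\le B_n-\kappa$. Put
\[
u_n=\max\Big\{\sum_{k<n}(A_k+\kappa),\ \sum_{k\ge n}(\kappa-B_k)\Big\},\qquad w_n=e^{u_n},
\]
where the sums run over the steps of the arc; on a half-line only the finite sum is kept. The endpoints of the arc lie in $K_L$. Hence the first sum is at most $L-\lambda(t_n-\inf I)$ and the second is at most $L-\lambda(\sup I-t_n)$. It follows that $w_n=1$ at the endpoints and
\begin{equation}\label{e.weights}
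w_n\le e^{L-\lambda\dist(t_n,\partial I)},\qquad A_n+\kappa\le u_{n+1}-u_n\le B_n-\kappa.
\end{equation}

\smallskip\noindent\emph{The fixed point.}
Number the cut points along the whole chain, counting each junction once, and call them nodes. At an interior node use the section $\Sigma(f_{t_n}x)$ with its chart, and put $\xi_n^\pm=0$. At a junction use $\Sigma(z_i)$, and let $\xi_n^-$ and $\xi_n^+$ be the coordinates of the incoming and outgoing endpoints. Thus $\|\xi^\pm_n\|\le rw_n$ at every node. Write the holonomy from node $n$ to node $n+1$ as
\[
v\longmapsto\xi^-_{n+1}+g_n(v-\xi_n^+),\qquad g_n(0)=0.
\]
It is a map $P_{t,x}$, composed at a junction with the short holonomy between $\Sigma(z_i)$ and the section through the endpoint. The set $K$ is compact in $\Reg(X)$ and the splitting is continuous. So, as $r\to0$, the derivative of this short holonomy becomes uniformly close to an isometry preserving the splittings.

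Let $H_n$ be the block diagonal part of $D_0g_n$, and let $R_n=g_n-H_n$. For small $r$ we have $\|H_n|_E\|\le2e^{A_n}$ and $\|(H_n|_F)^{-1}\|\le2e^{-B_n}$. By Lemma~\ref{l.Liao}, the Lipschitz constant of $R_n$ on the ball of radius $3e^Lr$ tends to $0$ with $r$, uniformly. Give node $n$ the norm $\|\cdot\|_n=\|\cdot\|/w_n$. The ratios $w_n/w_{n+1}$ are bounded. By \eqref{e.weights}, in these norms and for $r\le r_0$,
\begin{equation}\label{e.hyp}
\|H_n|_E\|,\quad\|(H_n|_F)^{-1}\|,\quad\operatorname{Lip}R_n\ \le\ \vep/10.
\end{equation}
A sequence $(v_n)$ is an orbit of the holonomies if and only if
\begin{align*}
v_n^E&=\big[\xi_n^-+g_{n-1}(v_{n-1}-\xi^+_{n-1})\big]^E,\\
v_n^F&=[\xi_n^+]^F+(H_n|_F)^{-1}\big[v_{n+1}-\xi^-_{n+1}-R_n(v_n-\xi_n^+)\big]^F.
\end{align*}
By \eqref{e.hyp}, the right-hand sides define an $(\vep/5)$-contraction of the set of sequences with $\sup\|v_n\|_n\le2r$. Its values satisfy $\sup\|v_n\|_n\le(1+\vep)r$. The fixed point gives an orbit and the points $y_i$.

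The flight time of this orbit from node $n$ to node $n+1$ is $t_{n+1}-t_n+O(rw_n)$. On each arc, synchronize the two orbits at a node nearest to the midpoint, or at infinity for a half-line. By \eqref{e.weights}, the accumulated time error at node $n$ is $O(re^{-\lambda\dist(t_n,\partial I)})$. This proves \eqref{e.trace} and the statement about $I'$.

\smallskip\noindent\emph{Closed chains.}
Here the fixed point gives a periodic orbit $\gamma$. By \eqref{e.hyp} and the cone criterion, it is hyperbolic of index $\dim E$. It lies within $O(r)$ of $\Lambda$, so it is contained in $\Lambda$ if $\Lambda$ is isolated and $r_0$ is small.

Suppose that $\Lambda$ is a chain recurrence class. Let $x$ be the initial point of the chain, and form the open chain made of $x^-$, then $2k$ copies of the closed chain, then $x^+$. The equations above only couple adjacent nodes. Hence the solutions for the two chains differ by at most $4r(\vep/5)^k$ at the central junction. We have found orbits that pass arbitrarily close to $\gamma$ and have their $\alpha$- and $\omega$-limit sets in $\Lambda$. Therefore $\gamma\subset\Lambda$.
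\end{proof}

For a closed chain we always use the periodic orbit just constructed. When the chain consists of one arc, we call its trace the \emph{closing} of that arc.

The constants in $O(r)$ will depend on the gauge, the block and $\vep$, but not on the chain. Two consequences of \eqref{e.trace} will be used repeatedly.
\begin{itemize}
\item[(T1)] A finite arc and its trace are at $D^*$-distance $O(r)$.
\item[(T2)] For a fixed Lipschitz function on $M$, the integrals over corresponding finite pieces of an arc and of its trace differ by $O(r)$, whatever their length.
\end{itemize}
We enlarge $T_*$ so that $T_*\ge T_1+1$. We also decrease $r_0$ so that the finitely many errors $O(r)$ that will be compared with $\rho_1$ or $\rho_0$ are less than $\rho_1/10$.

If $S\subset K\cap\Sigma_r(z)$, an \emph{$S$-arc} is a finite arc of length at least $T_*$ with both endpoints in $S$. The next lemma is Katok's closing argument \cite{Kat}; compare \cite{WYZ}.

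\begin{lemma}\label{l.Katok}
Let $S=K\cap\Sigma_r(z)$, with $z\in K$ and $r\le r_0$. Let $\mu$ be ergodic, and let $Z\subset S$ be a Borel set with $\hat\mu(Z)>0$. For large $t$ there are families $\cE_t$ of $S$-arcs such that:
\begin{enumerate}
\item the closings of distinct arcs of $\cE_t$ lie on distinct periodic orbits;
\item uniformly on $\cE_t$ as $t\to\infty$, the arcs have length $t+o(t)$, visit $Z$ a total of $\hat\mu(Z)t+o(t)$ times, and have empirical measures tending to $\mu$;
\item $\liminf_{t\to\infty}\frac1t\log\#\cE_t\ge h_\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the ergodic theorem and Egorov's theorem, there is a compact set $Y\subset S$ with $\hat\mu(Y)>0$ on which the empirical measures and the frequencies of visits to $Z$ converge uniformly. For $x\in Y$ let $t_x$ be the first time after $t$ at which the orbit visits $S$. The arcs $(x,t_x)$ satisfy (2). Form $\cE_t$ by keeping one of them for each periodic orbit that occurs as a closing.

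Fix $\delta>0$. By \eqref{e.trace} there is $R$, independent of $t$, such that each point of $B=f_{[R,R+\rho_0]}Y$ is within $d_{t-3R}$-distance $\delta/2$ of a point on one of these periodic orbits. Each of these orbits can be cut into $O(t/\delta)$ pieces of $d_{t-3R}$-diameter less than $\delta/2$. Thus $B$ is covered by $O(t/\delta)\#\cE_t$ balls of radius $\delta$ for $d_{t-3R}$. The measure $\mu(B)=\rho_0\hat\mu(Y)$ depends on neither $t$ nor $\delta$. Now (3) follows from Katok's entropy formula \cite[Theorem 1.1]{Kat}, applied to a map $f_s$ for which $\mu$ is ergodic \cite{PS}.
\end{proof}

\section{Estimates near singularities}

Lemma~\ref{l.sep} separates periodic orbits in the metric $d^*$, whereas entropy is computed with $d$. We now show that the difference costs no entropy. Related estimates for scaled tubular neighborhoods appear in \cite{SYY,MRW}.

\begin{lemma}\label{l.cover}
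Let $Q\subset\Lambda\cap\Reg(X)$ be compact and let $\rho,\kappa\in(0,1)$. There is $\delta>0$ such that, for all $t\ge0$, every subset of $Q$ of $d_t$-diameter at most $\delta$ is a union of at most $e^{\kappa t}$ sets of $d_t^*$-diameter at most $\rho$.
\end{lemma}

\begin{proof}
We claim that there are an integer $n$ and an open neighborhood $V$ of $\Lambda\cap\Sing(X)$, disjoint from $Q$, with the following property: each subset of $V\cap\Reg(X)$ of $d^*$-diameter at most $1$ is a union of at most $e^{\kappa n}$ sets of $d^*_n$-diameter at most $\rho$.

In a chart at a singularity, $X(x)=Ax+o(|x|)$ with $A$ invertible. Hence $|X(x)|$ is comparable to $|x|$, and $d^*(x,y)\le C|x-y|/|x|$ when $|x-y|\le|x|/2$. Since $\log|X|$ is Lipschitz for $d^*$, a set as in the claim lies in a shell $\{a\le|x|\le Ca\}$ about one singularity.

Consider first the linear flow, for which we may take $a=1$. Decompose $x=\sum x_\lambda$ according to the real parts $\lambda$ of the eigenvalues of $A$. For $0\le s\le n$,
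\[
C^{-1}n^{-\dm}e^{\lambda s}|x_\lambda|\le|e^{sA}x_\lambda|\le Cn^{\dm}e^{\lambda s}|x_\lambda|.
\]
Partition the bounded range of each component $x_\lambda$ into the ball of radius $e^{-(2\|A\|+1)n}$ about $0$, and sets whose diameter is at most $n^{-2\dm-1}$ times their distance to $0$. This requires $O(n)$ dyadic shells, with polynomially many sets in each. If $x$ and $y$ are in the shell $\{1\le|x|\le C\}$ and in the same cell of the product partition, then
\[
|e^{sA}(x_\lambda-y_\lambda)|\le\max\{C^2n^{-1}|e^{sA}x_\lambda|,\ 2e^{-n}|e^{sA}x|\},\qquad0\le s\le n.
\]
So $|e^{sA}(x-y)|\le O(1/n)|e^{sA}x|$. Fix $n$ so large that there are at most $e^{\kappa n}$ cells and the factor $O(1/n)$ is much smaller than $\rho$. For this $n$ we have $f_sx=e^{sA}x+o(|x|)$ as $x\to0$, uniformly in $s\in[0,n]$. The claim follows by taking $V$ small.

The set $\Lambda\setminus V$ is compact and regular. Choose $\delta$ such that every set of diameter at most $\delta$ that meets $\Lambda\setminus V$ has $d_n^*$-diameter at most $\rho$. A set as in the lemma then has $d^*_n$-diameter at most $\rho$. Let $Y$ be a subset of it with $d^*_{kn}$-diameter at most $\rho$, where $1\le k\le t/n$. Either the claim or the choice of $\delta$ applies to $f_{kn}Y$. So $Y$ is a union of at most $e^{\kappa n}$ sets of $d^*_{(k+1)n}$-diameter at most $\rho$. Induction on $k$ finishes the proof.
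\end{proof}

For an invariant measure $\nu$ on $\Lambda$, define the local growth rate
\[
\gr(\nu)=\inf_{\cV}\ \limsup_{t\to\infty}\frac1t\log^+\#\{\gamma\in\Pi_\Lambda(t):\mu_\gamma\in\cV\},
\]
where $\cV$ ranges over the neighborhoods of $\nu$. This function is upper semicontinuous by construction.

\begin{proposition}\label{p.growth}
The following hold.
\begin{enumerate}
\item $\gr(\nu)\le h_\nu$ for every invariant measure $\nu$ on $\Lambda$.
\item If $\mu$ is ergodic, with positive entropy and index $j$, then $\gr(\mu)=h_\mu$ and $\mu(\Lambda_j)=1$.
\item $\#\Pi_\Lambda(t)\le e^{ht+o(t)}$, and there is an ergodic MME.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $0<g<\gr(\nu)$ and $\rho=\rho_1/2$. By the pigeonhole principle, there are $t_k\to\infty$ and families of at least $e^{gt_k}$ orbits with periods in $(t_k-\rho,t_k]$, whose measures tend uniformly to $\nu$. Since the singularities are hyperbolic, some compact set $Q\subset\Lambda\cap\Reg(X)$ meets every orbit in $\cP(\Lambda)$. Choose a point of $Q$ on each orbit of the $k$th family. By Lemma~\ref{l.sep}, these points are at mutual $d^*_{t_k}$-distance greater than $\rho$.

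Given $\kappa$, Lemma~\ref{l.cover} shows that a maximal $(t_k,\delta/2)$-separated subset of them has at least $e^{(g-\kappa)t_k}$ points. The averages of the empirical measures of length $t_k$ over these subsets tend to $\nu$. Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Wal} gives $h_\nu\ge g-\kappa$.

(2) By (H3) and Lemma~\ref{l.gauge}, the set $\Gamma=\supp\mu$ has a gauge adapted to $\mu$. So Lemma~\ref{l.Katok} applies with a suitable $S$ and $Z=S$. The closings have index $j$, and their measures tend to $\mu$ by (T2). This gives $\gr(\mu)\ge h_\mu$ and $\mu(\Lambda_j)=1$.

(3) The bound follows from (1) and the compactness of the space of invariant measures. Take ergodic measures with entropies tending to $h$ that converge to some $\nu$. By (1), (2) and upper semicontinuity, $h_\nu\ge\gr(\nu)\ge h$. Almost every ergodic component of $\nu$ is then an MME.
\end{proof}

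\section{Surgery and mixing}

In this section $\mu$ is an ergodic MME. We fix a block $K$ of a dominated set $\Gamma$ as in Section~\ref{s.blocks}, a number $\vep\in(0,1]$, a point $z\in K$ and a radius $r\le r_0$. We put $S=K\cap\Sigma_r(z)$.

\subsection{The surgery inequality}

A \emph{surgery} consists of the following data.
\begin{itemize}
\item A compact set $Z\subset S$.
\item A continuous function $\tau$ on $Z$, giving the length to be removed. Either $\tau\equiv0$, or the arcs $(x,\tau(x))$ are $S$-arcs at mutual $D^*$-distance at most $\rho_1/2$.
\item A piece $w$ to be inserted. It is an $S$-arc of length $|w|$, or it is empty and $|w|=0$.
\end{itemize}
For $x\in Z$ consider the open chain $\big(x^-,\,w,\,(f_{\tau(x)}x)^+\big)$, with all centers equal to $z$. The \emph{outcome} $Z'\subset\Sigma_{(1+\vep)r}(z)$ is the set of first junction points of all orbits that trace one of these chains. It is compact, because tracing is a closed condition. We speak of an \emph{insertion} if $\tau\equiv0$, and of a \emph{deletion} if $w$ is empty.

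\begin{proposition}\label{p.surgery}
Every surgery satisfies
\[
\hat\mu(Z')\ge e^{-h\theta}\hat\mu(Z),\qquad\text{where }\theta=|w|-\min\tau+4C_*r.
\]
\end{proposition}

\begin{proof}
Put $a=\hat\mu(Z)$ and $b=\hat\mu(Z')$. We may assume that $a>0$. Fix $\zeta\in(0,a)$. Choose a compact neighborhood $W$ of $Z'$ in $\Sigma(z)$ with $\hat\mu(W)<b+\zeta$. Then choose a neighborhood $\cV$ of $\mu$ such that $\hat\nu(W)<b+\zeta$ for all invariant $\nu\in\cV$.

There is $R\ge T_*$ with the following property. Suppose that a chain contains, consecutively, an arc of length at least $R$ ending at some $x\in Z$, the piece $w$, and an arc of length at least $R$ starting at $f_{\tau(x)}x$. Then the junction point of a tracing orbit that corresponds to $x$ lies in $W$. Otherwise, letting $R\to\infty$ and passing to a limit in \eqref{e.trace}, we would get a point of $Z'$ outside the interior of $W$. Put $R'=R+\max\tau$.

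Fix a small $\beta>0$. For large $t$ let $m=\lfloor\beta t\rfloor$, and let $\cE_t$ be given by Lemma~\ref{l.Katok}.

\smallskip\noindent\emph{Inputs.}
An input is an arc of $\cE_t$ together with $m$ of its times of visit to $Z$, called sites. The sites must be at distance at least $R'$ from each other and from the ends of the arc. Each site or end excludes at most $2R'/\rho_0+1$ visits. So if $\beta$ is small, the number of inputs is at least
\begin{equation}\label{e.inputs}
e^{ht-o(t)}\frac{((a-\zeta)t)^m}{m!}.
\end{equation}

\smallskip\noindent\emph{Outputs.}
At each site, where the arc passes through some $x\in Z$, remove $(x,\tau(x))$ and insert $w$. Join the two ends of the arc. This gives a closed $r$-chain with at most $2m+1$ arcs, which is traced by some $\gamma\in\cP(\Lambda)$. The total length $t'$ of the traces satisfies
\[
t'\le t'':=(1+\beta\theta)t+o(t).
\]
The output consists of the junction point $y_0\in\gamma\cap\Sigma(z)$ at which the ends were joined, the length $t'$, and the set of $m$ times in $[0,t')$ at which the orbit of $y_0$ passes the junctions corresponding to the sites. At these times it is in $W$.

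By (T2), the integrals of a fixed Lipschitz function over the original arc and over $(y_0,t')$ differ by $O(m)$, with a constant independent of $\beta$. Hence $\mu_\gamma\in\cV$ if $\beta$ is small and $t$ is large. The orbit of $y_0$ therefore visits $W$ at most $(b+\zeta)t''$ times during $[0,t')$. Each $\gamma$ gives $O(t^2)$ pairs $(y_0,t')$. By Proposition~\ref{p.growth}(3), the number of outputs is at most
\begin{equation}\label{e.outputs}
e^{ht''+o(t)}\frac{((b+\zeta)t'')^m}{m!}.
\end{equation}

\smallskip\noindent\emph{The output determines the input.}
The trace of each copy of $w$ ends at the unique visit to $\Sigma(z)$ that occurs within $O(r)$ of time $|w|$ after its start. So the output determines the traces of all arcs of the chain.

Suppose that two inputs have the same output. Cut the two original arcs into their kept and removed pieces. Corresponding kept pieces are $O(r)$-close, by (T1). Corresponding removed pieces are $\rho_1/2$-close, by assumption. Using (T1) again, the closings of the two arcs can be cut into corresponding pieces that are $\rho_1$-close and have length at least $T_1$. By Lemma~\ref{l.sep} the closings lie on one periodic orbit. By Lemma~\ref{l.Katok}(1) the two arcs are equal.

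The first sites of the two inputs are now visits of the same arc to $\Sigma(z)$ at times $O(r)$ apart, so they are equal. By induction all sites are equal.

\smallskip
Thus \eqref{e.inputs} is at most \eqref{e.outputs}. Take logarithms, divide by $\beta t$, and let $t\to\infty$. We get
\[
\log\frac{a-\zeta}{b+\zeta}\le h\theta+\log(1+\beta\theta).
\]
Let $\beta\to0$ and then $\zeta\to0$.
\end{proof}

\subsection{The Hopf argument}

Let $W^s(x)$ be the set of points $y$ with $d(f_tx,f_ty)\to0$ as $t\to+\infty$. Let $\cH^s$ consist of those $\phi\in L^2(\mu)$ for which there is a set of full measure on which $y\in W^s(x)$ implies $\phi(y)=\phi(x)$. Define $W^u(x)$ and $\cH^u$ by reversing time. Both spaces are closed and flow-invariant. Put
\[
\cH=\cH^s\cap\cH^u,\qquad G=G_\mu=\{t\in\RR:\phi\circ f_t=\phi\text{ for all }\phi\in\cH\}.
\]
This is a closed subgroup of $\RR$ that depends only on $\mu$.

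For $\phi\in L^2(\mu)$, every weak limit of $\phi\circ f_{t_n}$ with $t_n\to+\infty$ belongs to $\cH$ \cite{Cou}. We recall the reason. For Lipschitz $\phi$ the limit is in $\cH^s$ by the Banach--Saks theorem, and this extends to all $\phi$ by density. Likewise, limits as $t_n\to-\infty$ are in $\cH^u$. By duality, $\phi\circ f_{t}\to0$ weakly as $t\to+\infty$ whenever $\phi\perp\cH^u$. So the original limit is also in $\cH^u$.

\begin{proposition}\label{p.Hopf}
If $\hat\mu(S)>0$, then the length of every $S$-arc is within $4C_*r$ of $G$. Moreover, one of the following holds.
\begin{enumerate}
\item $G=\RR$ and $\mu$ is mixing.
\item $G=c\ZZ$ with $c>0$, the measure $\mu$ is not mixing, and for all Borel sets $B$,
\[
\lim_{t\to\infty}\int_t^{t+c}\mu(B\cap f_{-s}B)\,ds=c\,\mu(B)^2.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The space $\cH$ is stable under truncation and under averaging along the flow. It therefore has a dense sequence of bounded Borel functions $\phi_n$, each of which is Lipschitz along orbits with a uniform constant. Let $\Omega_0$ be a Borel set of full measure on which all the $\phi_n$ are constant along the sets $W^s$ and $W^u$. Let $\Omega$ be the set of points $x$ such that $f_sx\in\Omega_0$ for almost every $s$, and such that the Birkhoff averages of $|\phi_n\circ f_q-\phi_n|^2$ at $x$ converge to the integral for all $n$ and all rational $q$. This set is invariant and has full measure.

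We claim that if $x,y\in\Omega$, $y\in W^u(x)$ and $f_ty\in W^s(x)$, then $t\in G$. Indeed, $\phi_n(f_sy)=\phi_n(f_sx)=\phi_n(f_{s+t}y)$ for almost every $s$, and hence for every $s$. Taking Birkhoff averages at $y$ gives $\|\phi_n\circ f_q-\phi_n\|_2\le C_n|q-t|$ for rational $q$. So $\phi_n\circ f_t=\phi_n$, which proves the claim.

Let $w$ be an $S$-arc. Insert it at a compact set $Z\subset S\cap\Omega$ with $\hat\mu(Z)>0$. By Proposition~\ref{p.surgery}, the outcome meets $\Omega$. Hence some chain $(x^-,w,x^+)$ with $x\in\Omega$ is traced by an orbit in $\Omega$. By \eqref{e.trace}, this orbit contains a point $y\in W^u(x)$ such that $f_ty\in W^s(x)$ for some $t$ within $4C_*r$ of $|w|$. The first assertion follows from the claim.

Sets $S$ with $\hat\mu(S)>0$ exist, and they have arbitrarily long $S$-arcs. So $G\ne\{0\}$. If $G=\RR$, then $\cH$ consists of constants by ergodicity, and $\mu$ is mixing. If $G=c\ZZ$, then $\cH$ contains a non-constant $f_c$-invariant function, and $\mu$ is not mixing. In that case, for any weak limit $\phi$ of $1_B\circ f_{t_n}$, the function $\int_0^c\phi\circ f_s\,ds$ is flow-invariant. It therefore equals $c\mu(B)$, which gives the limit in (2).
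\end{proof}

Suppose that $G=c\ZZ$, $\hat\mu(S)>0$ and $4C_*r<c/8$. Then
\begin{equation}\label{e.periods}
\text{every periodic orbit that meets $S$ has its period in $G$,}
\end{equation}
because all large multiples of that period lie within $c/8$ of $c\ZZ$.

For a bounded interval $I$, let $|I|_G$ be its length if $G=\RR$, and let $|I|_G=c\,\#(I\cap c\ZZ)$ if $G=c\ZZ$. For compact $Y\subset S$ define a measure on $\RR$ by
\[
\cR_Y(I)=\int_Y\#\{s\in I:f_sx\in Y\}\,d\hat\mu(x).
\]

\begin{corollary}\label{c.returns}
As $t\to\infty$ in $G$,
\[
\cR_Y(t+I)\to|I|_G\,\hat\mu(Y)^2.
\]
If $G=\RR$, this holds for every bounded interval $I$. If $G=c\ZZ$ and $4C_*r<c/8$, it holds for $I=[-b,b]$ with $c/8\le b\le c/2$.
\end{corollary}

\begin{proof}
We may assume that $\hat\mu(Y)>0$. For $B=f_{[0,u]}Y$ with $0<u\le\rho_0$ we have
\[
\mu(B\cap f_{-s}B)=\int\max(u-|s-s'|,0)\,d\cR_Y(s').
\]
So the integral of the left side over $s\in[s_1,s_2]$ lies between $u^2\cR_Y([s_1+u,s_2-u])$ and $u^2\cR_Y([s_1-u,s_2+u])$. If $G=\RR$, use mixing and let $u\to0$. If $G=c\ZZ$, then on $[T_*,\infty)$ the measure $\cR_Y$ is carried by the open $c/8$-neighborhood of $G$. For $u\le c/4$, the integral over $[t-c/2,t+c/2]$ therefore equals $u^2\cR_Y(t+I)$. Now apply Proposition~\ref{p.Hopf}(2).
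\end{proof}

\section{Counting and equidistribution: proof of Theorems \ref{m.A} and \ref{m.B}}

For a set $\cV$ of measures, consider the measure on $\RR$ given by
\[
\cQ_\cV=\sum_{\gamma\in\cP(\Lambda),\ \mu_\gamma\in\cV}\ell(\gamma)e^{-h\ell(\gamma)}\,\delta_{\ell(\gamma)}.
\]
We first count the orbits whose measures are close to one ergodic MME.

\begin{proposition}\label{p.local}
Let $\mu$ be an ergodic MME and $G=G_\mu$. Let $I$ be a compact interval of positive length, with $I=[-c/4,c/4]$ if $G=c\ZZ$. Given $\delta>0$, for every sufficiently small neighborhood $\cV$ of $\mu$ the measure $\cQ_\cV$ is carried by $G$, and
\[
\limsup_{t\to\infty,\ t\in G}\big|\cQ_\cV(t+I)-|I|_G\big|\le\delta.
\]
\end{proposition}

The proof occupies the next three subsections. A \emph{loop at $S$} is an $S$-arc $(p,\tau)$ with $f_\tau p=p$, where $\tau$ need not be the prime period. Lemma~\ref{l.sep} shows that
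\begin{equation}\label{e.loops}
\text{two loops at $S$ whose $D^*$-distance is at most $\rho_1$ are equal.}
\end{equation}

\subsection{Choice of a section}

Let $j$ be the index of $\mu$, and take $\Gamma=\Lambda_j$ with a gauge adapted to $\mu$. Choose $L$ with $\mu(K_L)>0$. By differentiation of measures, there is $z\in K_L$ such that
\[
\liminf_{r\to0}r^{-\dm}\mu(K_L\cap B(z,r))>0.
\]
For small $r$ put
\[
S_r=K_{L+\sqrt r}\cap\Sigma_r(z).
\]
By \eqref{e.shift}, the set $f_{[-r,r]}S_r$ contains $K_L\cap B(z,r/C)$ for a constant $C$. Hence $\hat\mu(S_r)\ge C^{-1}r^{\dm-1}$, after increasing $C$.

Fix a small $\vep>0$, and use Proposition~\ref{p.shadow} with this $\vep$ and $K=K_{L+1}$. Write $r^\pm=(1+\vep)^{\pm1}r$ and $q=(1+\vep)^{2\dm}$. If $\hat\mu(S_{r^+})>q\hat\mu(S_{r^-})$ held for all small $r$, we would have $\hat\mu(S_r)=O(r^{\dm})$. So there are arbitrarily small $r$ such that
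\begin{equation}\label{e.scale}
0<a:=\hat\mu(S_{r^-})\le\hat\mu(S_r)\le\hat\mu(S_{r^+})\le qa.
\end{equation}
Fix such an $r$, small enough for Corollary~\ref{c.returns} and \eqref{e.periods} to apply at the radius $r^+\le r_0$. We may also assume that the errors coming from (T2) below satisfy
\begin{equation}\label{e.sqrt}
\sqrt r+O(r)\le\sqrt{r^+}\le1.
\end{equation}
This is the reason for the square root in the definition of $S_r$.

By \eqref{e.limit}, every orbit whose measure is close enough to $\mu$ has index $j$, and so lies in $\Gamma$. By Lemma~\ref{l.lsc} and upper semicontinuity, for every small enough neighborhood $\cV$ of $\mu$,
\begin{equation}\label{e.visits}
a/q\le\hat\mu_\gamma(S_r)\le\hat\mu_\gamma(S_{r^+})\le q^2a\qquad\text{whenever }\mu_\gamma\in\cV.
\end{equation}
In particular these orbits meet $S_r$, and \eqref{e.periods} shows that $\cQ_\cV$ is carried by $G$. Let $I^+$ and $I^-$ be obtained by enlarging and shrinking $I$ by $2C_*r$ at each end.

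\subsection{The lower bound}

The quantity $\cR_{S_r}(t+I^-)$ measures the $S_r$-arcs $(x,t')$ with $t'\in t+I^-$. Each $x$ gives boundedly many of them. We apply the ergodic theorem and (T2), and discard a set of points $x$ whose $\hat\mu$-measure tends to $0$ as $t\to\infty$. For each remaining arc, the closing $(p,\tau)$ has its measure in $\cV$, and $\alpha^E$ and $\alpha^F$ have negative integrals over it.

For such a closing we have $\tau\in t+I$ and $p\in\Lambda_j\cap\Sigma_{r^+}(z)$. Both endpoints of $(x,t')$ lie in $K_{L+\sqrt r}$. By (T2), the two integrals in \eqref{e.block} at $p$ are at most $L+\sqrt r+O(r)$ for times up to $\tau$. The same bound holds for all times, since a full turn contributes a negative amount. By \eqref{e.sqrt}, $(p,\tau)$ is a loop at $S_{r^+}$.

Given this loop, let $Z$ be the set of initial points of the $S_r$-arcs whose $D^*$-distance to $(p,\tau)$ is at most the bound in (T1). The set $Z$ is compact. The length of such an arc is determined by its initial point and depends continuously on it. Deleting these arcs is therefore a surgery. A point of the outcome traces the past of one point of $S_r$ and the future of another. By (T2) and \eqref{e.sqrt}, $Z'\cap\Gamma\subset S_{r^+}$. Since $\mu(\Gamma)=1$, Proposition~\ref{p.surgery} and \eqref{e.scale} give
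\[
\hat\mu(Z)\le e^{-h\tau+O(r)}\,qa.
\]

Now sum over the loops. By Proposition~\ref{p.growth}(3), at most $e^{ht/2+o(t)}$ of them have a length that is not the prime period, and these contribute $o(1)$. By \eqref{e.visits}, an orbit $\gamma$ with $\mu_\gamma\in\cV$ carries at most $q^2a\,\ell(\gamma)$ of the others. Thus
\[
\cR_{S_r}(t+I^-)\le e^{O(r)}q^3a^2\,\cQ_\cV(t+I)+o(1).
\]
Corollary~\ref{c.returns} and \eqref{e.scale} yield
\begin{equation}\label{e.lower}
\liminf_{t\to\infty,\ t\in G}\cQ_\cV(t+I)\ge e^{-O(r)}q^{-3}|I^-|_G.
\end{equation}

\subsection{The upper bound}\label{ss.upper}

Let $(p,\tau)$ be a loop at $S_r$ with $\tau\in t+I$. Insert it at $Z=S_r$. By Proposition~\ref{p.surgery}, the outcome $Z'(p,\tau)$ has $\hat\mu$-measure at least $e^{-h\tau-O(r)}a$. Each $y\in Z'(p,\tau)$ is the initial point of an arc $(y,t')$ that traces the loop. This arc has both endpoints in $\Sigma_{r^+}(z)$, and $t'\in t+I^+$.

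Since $p$ is periodic and lies in a block, $\alpha^E$ and $\alpha^F$ have non-positive integrals over the loop. By (T2), the integrals in \eqref{e.block} at $y$ and at $f_{t'}y$ are therefore at most $L+\sqrt r+O(r)$. Almost every $y$ lies in $\Gamma$, and for such $y$ the arc $(y,t')$ is an $S_{r^+}$-arc. By (T1) and \eqref{e.loops}, this arc determines the loop. Consequently
\[
e^{-O(r)}a\sum_{(p,\tau)}e^{-h\tau}\le\cR_{S_{r^+}}(t+I^+).
\]
By \eqref{e.visits}, the sum is at least $(a/q)\cQ_\cV(t+I)$. Corollary~\ref{c.returns} and \eqref{e.scale} yield
\begin{equation}\label{e.upper}
\limsup_{t\to\infty,\ t\in G}\cQ_\cV(t+I)\le e^{O(r)}q^3|I^+|_G.
\end{equation}
Choosing first $\vep$ and then $r$ small, we make the right sides of \eqref{e.lower} and \eqref{e.upper} $\delta$-close to $|I|_G$. This proves Proposition~\ref{p.local}. \qed

\medskip
Insertion also gives a cruder bound that holds for any section of positive measure.

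\begin{lemma}\label{l.atypical}
Let $K$ be any block, and let $S=K\cap\Sigma_r(z)$ with $z\in K$ and $r\le r_0$, where $r_0$ corresponds to $\vep=1$. Let $\mu$ be an ergodic MME with $\hat\mu(S)>0$, and let $\cV$ be a neighborhood of $\mu$. Then the number of loops at $S$ with length in $(t-1,t]$ and measure outside $\cV$ is $o(e^{ht})$.
\end{lemma}

\begin{proof}
Insert each such loop at $Z=S$. Each outcome has $\hat\mu$-measure at least $C^{-1}e^{-ht}$. A point of $\Sigma(z)$ has boundedly many return times in $[t-2,t+1]$. By (T1) and \eqref{e.loops}, it belongs to boundedly many outcomes. By (T2), for large $t$, the empirical measure of $(y,t)$ stays a fixed distance from $\mu$ whenever $y$ is in one of the outcomes. By the ergodic theorem, the union of the outcomes has measure $o(1)$.
\end{proof}

\subsection{The remaining orbits}

To show that all other periodic orbits are negligible, we need one more assumption.
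\begin{itemize}
\item[(H4)] Two ergodic MMEs of $\Lambda$ carried by the same chain recurrence class have indices that differ by at most one.
\end{itemize}
It gives the following recurrence property, which is modeled on strong positive recurrence \cite{BCS}; see also \cite{LL}.

\begin{lemma}\label{l.SPR}
Assume (H4). Let $\nu$ be an MME that is a limit of measures of orbits in $\cP(\Lambda)$ of index $j$. Then $1\le j\le\dm-2$. There are a gauge on $\Lambda_j$ and $b>0$ such that $\mu_\gamma(K_0)\ge b$ for all $\gamma\in\cP(\Lambda)$ of index $j$ with $\mu_\gamma$ close enough to $\nu$.
\end{lemma}

\begin{proof}
Almost every ergodic component of $\nu$ is an MME. So $\nu$ is regular, and its components are hyperbolic with exponents of both signs. Now \eqref{e.limit} excludes $j=0$ and $j=\dm-1$.

The support of $\nu$ lies in a Hausdorff limit of periodic orbits, and hence in one chain recurrence class. By (H4), the indices of the components are all at least $j$ or all at most $j$. Reversing time if necessary, we assume the former. By domination, the exponents along $E$ are the $j$ smallest ones. Hence $\lambda^E<0$ almost everywhere.

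By \eqref{e.limit} and Lemma~\ref{l.gauge}, there are $m,b>0$ and $\alpha^F\ge-m$ with $\int\alpha^Fd\nu<-2bm$. By dominated convergence,
\[
\frac1\chi\int\max(\lambda^E+\chi,-\chi)\,d\nu\to-1\qquad\text{as }\chi\to0.
\]
So Lemma~\ref{l.gauge} also gives $\chi>0$ and $\alpha^E\ge-\chi$ with $\int\alpha^Ed\nu<-(1-b)\chi$. Both inequalities persist for $\mu_\gamma$ near $\nu$. By \eqref{e.Pliss}, the two conditions defining $K_0$ hold on sets of $\mu_\gamma$-measure at least $1-b$ and $2b$ respectively. Their intersection has measure at least $b$.
\end{proof}

\begin{proposition}\label{p.global}
Assume (H4). There is a finite set $\cF$ of ergodic MMEs such that, for every neighborhood $\cV$ of $\cF$,
\[
\#\{\gamma\in\Pi_\Lambda(t,1):\mu_\gamma\notin\cV\}=o(e^{ht}/t).
\]
\end{proposition}

\begin{proof}
Fix an invariant measure $\nu$ and an index $j$. By compactness, it suffices to find a neighborhood $\cW$ of $\nu$ and a finite set $\cF$ for which the estimate holds among the orbits of index $j$ with $\mu_\gamma\in\cW$. If $h_\nu<h$, this follows from Proposition~\ref{p.growth}(1). It is trivial if $\nu$ is not a limit of measures of such orbits. We may therefore apply Lemma~\ref{l.SPR}.

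Let $r_0$ correspond to the block $K_1$ and to $\vep=1$. Take $u\in(0,\rho_0/2]$ with $\|\alpha\|u\le1$. Cover $K_0$ by finitely many flow boxes $f_{[-u,u]}\Sigma_{r_0}(z_i)$ with $z_i\in K_0$, and put $S^i=K_1\cap\Sigma_{r_0}(z_i)$. By \eqref{e.shift}, the sets $f_{[-u,u]}S^i$ cover $K_0$. For small $\cW$, the orbits under consideration thus satisfy $\sum_i\hat\mu_\gamma(S^i)\ge b/(2u)$.

Let $J$ be the set of $i$ with $\hat\nu(S^i)>0$. By upper semicontinuity, after shrinking $\cW$ we have
\[
\sum_{i\in J}\#(\gamma\cap S^i)\ge\frac b{4u}\,\ell(\gamma).
\]
For each $i\in J$ choose an ergodic component $\mu^i$ of $\nu$ that is an MME and has $\hat\mu^i(S^i)>0$. Let $\cF=\{\mu^i:i\in J\}$. Every orbit to be counted gives at least $b(t-1)/(4u)$ loops at the sets $S^i$, $i\in J$, with measure outside $\cV$. By Lemma~\ref{l.atypical} there are $o(e^{ht})$ such loops.
\end{proof}

\subsection{Period windows and equidistribution}

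\begin{theorem}\label{t.general}
The conclusions of Theorem~\ref{m.A} hold for every compact invariant set $\Lambda$ with positive entropy that satisfies (H1)--(H4).
\end{theorem}

\begin{proof}
Write $\cF=\{\mu_1,\dots,\mu_k\}$. Every ergodic MME belongs to $\cF$, since otherwise Propositions~\ref{p.local} and~\ref{p.global}, applied to disjoint neighborhoods, would contradict each other. By Proposition~\ref{p.growth}(3), $k\ge1$. Let $G_i=G_{\mu_i}$. Put $c_i=0$ if $G_i=\RR$, and otherwise define $c_i>0$ by $G_i=c_i\ZZ$. By Proposition~\ref{p.Hopf}, $c_i=0$ exactly when $\mu_i$ is mixing.

Fix small disjoint neighborhoods $\cV_i$ of the $\mu_i$, and let $\cV_0$ be the complement of their union. By Proposition~\ref{p.global}, $\cQ_{\cV_0}(t+I)\to0$ for every bounded interval $I$. For the same reason, shrinking $\cV_i$ changes $\cQ_{\cV_i}(t+I)$ only by $o(1)$. We may therefore let $\delta\to0$ in Proposition~\ref{p.local} while keeping $\cV_i$ fixed. So for $1\le i\le k$:
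\begin{itemize}
\item if $c_i=0$, then $\cQ_{\cV_i}(t+I)\to|I|$ for every bounded interval $I$;
\item if $c_i>0$, then $\cQ_{\cV_i}$ is carried by $c_i\ZZ$ and $\cQ_{\cV_i}(\{nc_i\})\to c_i$.
\end{itemize}
For $0\le i\le k$ we have the identity
\[
te^{-ht}\,\#\{\gamma\in\Pi_\Lambda(t,\Delta):\mu_\gamma\in\cV_i\}=\int_{(t-\Delta,t]}\frac ts\,e^{h(s-t)}\,d\cQ_{\cV_i}(s).
\]
For finite $\Delta$, the right side is $\Theta_{c_i}(t,\Delta)+o(1)$ if $i\ge1$, and $o(1)$ if $i=0$.

The measures $\cQ_{\cV_i}$ are uniformly bounded on intervals of length one. They are carried by $[\ell_0,\infty)$, where $\ell_0$ is the least period, and $t/s\le1+(t-s)/\ell_0$ for $\ell_0\le s\le t$. Hence the part of the integral with $s\le t-\Delta'$ tends to zero as $\Delta'\to\infty$, uniformly in $t$. The same estimates therefore hold for $\Delta=\infty$.

Summing over $i$ gives \eqref{e.A1}. The $\cV_i$ can be chosen so that $\int\varphi\,d\nu$ varies arbitrarily little on each of them, and the functions $\Theta_{c_i}$ are bounded. This gives \eqref{e.A2}.
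\end{proof}

\begin{proof}[Proof of Theorem \ref{m.A}]
By Lemma~\ref{l.H}, properties (H1)--(H3) hold and all ergodic MMEs have the same index. Apply Theorem~\ref{t.general}.
\end{proof}

\subsection{Homoclinically related orbits}

\begin{proof}[Proof of Theorem \ref{m.B}]
We take $\Gamma=\Lambda$.

\smallskip\noindent\emph{Uniqueness.}
Suppose that $\mu_1\ne\mu_2$ are ergodic MMEs. Choose a gauge adapted to both, a level $L\ge1$ with $\mu_i(K_{L-1})>0$, and points $z_i\in\supp(\mu_i|_{K_{L-1}})$. Use Proposition~\ref{p.shadow} with $K=K_{3L+7}$ and $\vep=1$, and fix a small $r\le r_0/2$. Put $Y_i=K_{L+1}\cap\Sigma_{r/2}(z_i)$. By Lemma~\ref{l.lsc} there are $b>0$ and disjoint closed neighborhoods $\cV_i$ of $\mu_i$ such that $\mu_\gamma\in\cV_i$ implies
\[
\hat\mu_\gamma(Y_i)\ge b,\qquad\int\alpha^Ed\mu_\gamma\le-b,\qquad\int\alpha^Fd\mu_\gamma\le-b.
\]
Choose such orbits $\gamma_i$ and points $p_i\in\gamma_i\cap Y_i$.

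Consider a heteroclinic orbit in $\Lambda$ from $\gamma_1$ to $\gamma_2$. There is $t_0$ such that $\alpha^E$ and $\alpha^F$ have negative integrals over every piece of it of length at least $t_0$. By continuity, its points that are close enough to $p_1$ or $p_2$ lie in $K_{L+2}$. So it contains an arc $w_{12}$, of length at least $T_*$, from $K_{L+2}\cap\Sigma_r(z_1)$ to $K_{L+2}\cap\Sigma_r(z_2)$. In the same way we get an arc $w_{21}$ in the opposite direction.

By Proposition~\ref{p.local}, there are $\Delta,b'>0$ such that, for large $t$, at least $b'e^{ht}$ loops $w$ at $Y_2$ have length in $(t-\Delta,t]$ and measure in $\cV_2$. Trace each closed chain $(w_{12},w,w_{21})$, and base the result at its junction point in $\Sigma_{2r}(z_1)$. By (T2), the integrals in \eqref{e.block} at this point are at most $3(L+2)+O(r)$ during one turn. Over a full turn they are negative when $t$ is large. So we obtain a loop at $S=K\cap\Sigma_{2r}(z_1)$.

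This loop has length $t+O(1)$, and its measure is within $o(1)$ of $\cV_2$. By (T1) and \eqref{e.loops}, it determines $w$. Since $\hat\mu_1(S)>0$, this contradicts Lemma~\ref{l.atypical}. Hence there is a unique MME $\mu$.

\smallskip\noindent\emph{The dichotomy.}
If $\mu$ is mixing, Theorem~\ref{m.A} gives the formulas in case (1). They show that arbitrarily short windows contain periods for all large $t$. So the periods generate a dense subgroup.

Suppose that $G_\mu=c\ZZ$. Take an open neighborhood $\cV$ of $\mu$ such that $\cQ_\cV$ is carried by $c\ZZ$, and an orbit $\gamma$ with $\mu_\gamma\in\cV$. Let $\gamma'\in\cP(\Lambda)$ be any other orbit. These two orbits and two transverse heteroclinic orbits between them form a hyperbolic subset of $\Lambda$. By the classical shadowing lemma there are periodic orbits that turn $n$ times near $\gamma$ and then $m$ times near $\gamma'$, with periods
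\[
n\ell(\gamma)+m\ell(\gamma')+\text{const}+o(1)\qquad\text{as }n,m\to\infty.
\]
They are close to $\Lambda$ and homoclinically related to $\gamma$, so they lie in $\Lambda$ by (H1). When $n/m$ is large their measures lie in $\cV$, and their periods lie in $c\ZZ$. Comparing $m$ with $m+1$ gives $\ell(\gamma')\in c\ZZ$. Formula \eqref{e.A1} with $t=nc$ and $\Delta=c$ now gives the asymptotic in case (2). In particular all large multiples of $c$ are periods, so the periods generate $c\ZZ$.

In both cases, equidistribution follows by dividing \eqref{e.A2} by \eqref{e.A1}.

\smallskip\noindent\emph{Mixing measures.}
Let $\nu$ be a regular mixing measure on $\Lambda$. By Lemmas~\ref{l.H} and~\ref{l.gauge}, there are a block $K$ and $z\in K$ such that $S=K\cap\Sigma_r(z)$ has $\hat\nu(S)>0$ for all small $r$. Apply mixing to the set $f_{[0,r]}S$. For every large $t$ we obtain an $S$-arc of length $t+O(r)$, and its closing also has length $t+O(r)$. Taking $r$ small and $t\in c/2+c\ZZ$ excludes case (2).
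\end{proof}

\begin{proof}[Proof of Corollary \ref{c.Lorenz}]
Extend the vector field from a trapping region to the three-sphere. The attractor is isolated and singular hyperbolic, hence multi-singular hyperbolic \cite{CLYZ}. Its SRB measure is regular, has positive entropy, and is mixing \cite{LMP}.

The unstable manifold of a periodic orbit is contained in $\Lambda$. It meets the usual cross-section in a curve transverse to the stable foliation, which projects to an interval. Since the one-dimensional map is locally eventually onto, the iterates of this interval meet each of its periodic orbits. So this unstable manifold crosses the stable manifold of every periodic orbit in $\Lambda$ transversely. Theorem~\ref{m.B} applies, and we are in case (1).
\end{proof}

\section{Application: star flows}

\begin{proof}[Proof of Theorem \ref{m.C}]
By Lemma~\ref{l.H}, the set $\Lambda=M$ satisfies (H1)--(H3).

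(1) Propositions~\ref{p.growth} and~\ref{p.local} do not use (H4). The first gives an ergodic MME and the bound $\#\Pi_M(t)\le e^{ht+o(t)}$. The second gives $\#\Pi_M(t)\ge C^{-1}e^{ht}/t$ for all large $t$.

(2) The assumption is (H4), so Theorem~\ref{t.general} applies. If $\dm\le4$, the index of an ergodic MME is $1$ or $2$, and (H4) holds. In any dimension, by \cite[Theorem 3]{BdL} and \cite{CLYZ}, there is an open and dense subset of $\xX^1_*(M)$ on which every chain recurrence class, other than a single singularity or periodic orbit, is multi-singular hyperbolic. On this subset (H4) follows from the last assertion of Lemma~\ref{l.H}.

(3) For a residual set of $C^1$ vector fields, any two distinct periodic orbits have incommensurable periods \cite{AAB}. Intersect this set with the open and dense set of (2). For each ergodic MME $\mu$, Proposition~\ref{p.local} shows that $G_\mu$ contains the periods of infinitely many orbits. Hence $G_\mu=\RR$. All the $c_i$ vanish, and \eqref{e.A1} becomes $\#\Pi_M(t)\sim ke^{ht}/(ht)$.
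\end{proof}

\end{document}
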